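\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\D{\mathbb{D}}
\newcommand\I{\mathbf{I}}
\newcommand\p{\mathbf{p}}
\newcommand\cB{\mathcal{B}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{center}
{\bf\LARGE Complete Weingarten surfaces\\[2mm] with normals in a hemisphere}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{0.6cm}

\begin{quote}
{\small
\noindent{\bf Abstract}\hspace*{0.1cm}
We prove that planes and circular cylinders are the only complete elliptic Weingarten surfaces in $\R^3$ whose Gauss image lies in a closed hemisphere. This answers a question of Sa Earp and Toubiana, and it extends the theorem of Hoffman, Osserman and Schoen from constant mean curvature to every elliptic Weingarten equation. We assume neither uniform ellipticity, nor bounded curvature, nor properness. We show that a complete solution with normals in an open hemisphere has bounded slope. We then compare it with Weingarten perturbations of the Scherk type minimal surfaces over quadrilaterals inscribed in a disk.

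\vspace*{0.2cm}
\noindent{\bf Keywords}\hspace*{0.1cm} Weingarten surface, Gauss map, multigraph, Scherk type surface

\vspace*{0.1cm}
\noindent{\bf MSC (2020):}\hspace*{0.1cm} 53A10, 53C42, 35J60}
\end{quote}

\section{Introduction}

Let $X:\Sigma\to\R^3$ be a connected immersed $C^2$ surface with unit normal $N$. We write $\I$ for its first fundamental form, $A=-dN$ for its shape operator, $\kappa_1\ge\kappa_2$ for its principal curvatures, and $H$, $K$ for its mean and Gaussian curvatures. Symmetric operators are identified with quadratic forms, and $|A|$ is the operator norm. The surface is an \emph{elliptic Weingarten surface} if
\begin{equation}\label{W}
H=g(H^2-K),\qquad g\in C^2([0,\infty)),\qquad 4t\,g'(t)^2<1\quad(t\ge0).
\end{equation}
The equation is \emph{uniformly elliptic} if $\sup 4t\,g'(t)^2<1$. It can always be written as $\kappa_2=f(\kappa_1)$, where $f$ is an involution of an open interval $I_f$, with $f'<0$ and with fixed point $g(0)$. See \cite[Section 2]{FGM}.

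Let $\nu$ be the third component of $N$. We denote by $\Pi$ both the projection $(x,y,z)\mapsto(x,y)$ and its composition with $X$. The open disk in $\R^2$ with centre $w$ and radius $r$ is $\D(w,r)$. We call $\Sigma$ a \emph{multigraph} if $\nu>0$. In that case $\Pi$ is a local diffeomorphism.

\subsection{Non-parametric Weingarten equation}
A multigraph is locally given by $z=u(x,y)$, and the gradient $Du$ is a well defined map on $\Sigma$. Equation \eqref{W} becomes an elliptic equation of class $C^2$ that involves only $Du$ and $D^2u$, so $u\in C^{3,\alpha}$ (see \cite[Chapter 17]{GT}). We use two standard consequences.

\smallskip
(A) The first derivatives of $u$ solve a linear elliptic equation without zero order term. Hence, for compact $E\subset\Sigma$, the set $Du(E)$ lies in the convex hull of $Du(\partial E)$. Equivalently, $N(E)$ lies in the spherical convex hull of $N(\partial E)$.

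\smallskip
(B) Let $u,v$ be solutions with $Du=Dv$ at a point. By a theorem of Bers \cite{Bers}, either $u-v$ is constant near that point, or the point is an isolated zero of $D(u-v)$, of index $1-k$. Here $k\ge2$ is the degree of the leading non-constant term of $u-v$. Thus $k\ge3$ if the Hessians also agree.

\subsection{Surfaces parameterized by the normal}
A function $h\in C^{2,\alpha}$ on a domain of the unit sphere defines the map $Y(n)=\nabla h(n)+h(n)n$, whose differential is $Q_h=\nabla^2h+h\,\mathrm{Id}$. If $\det Q_h<0$, then $Y$ is a negatively curved surface with support function $h$, normal $n$ and shape operator $A_Y=-Q_h^{-1}$. We call $Y$ a \emph{model} if its domain is a cap larger than the closed upper hemisphere $\mathbb S^2_+$. Its \emph{radius at} $n_0\in\mathbb S^2_+$ is
\[
\max_{n\in\mathbb S^2_+}|\Pi Y(n)-\Pi Y(n_0)|.
\]
The surface $Y$ is minimal if and only if $\tr Q_h=\Delta h+2h=0$. In a stereographic coordinate $q$ with $\mathbb S^2_+=\{|q|\le1\}$, it then has the Enneper--Weierstrass representation
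\begin{equation}\label{EW}
Y=\Big(\Re F,\ \Im F,\ \Im\int 2q\,\p\,dq\Big),\qquad F=\int\p\,dq+\overline{\int q^2\p\,dq},
\end{equation}
where $\p$ is holomorphic and has no zeros. At each point, $\p(q)\mapsto Q_h$ is a real linear isomorphism onto the trace-free symmetric operators.

\section{The Sa Earp--Toubiana problem}

This paper concerns the following question \cite[Question 2, p.~699]{ST}. In \cite{FGM} it is called the \emph{Bernstein problem for multigraphs}.

\begin{problem}\label{problem}
Are planes and cylinders the only complete elliptic Weingarten surfaces in $\R^3$ whose Gauss image lies in a closed hemisphere?
\end{problem}

For minimal surfaces the answer is contained in Osserman's theorem of 1959 \cite{Oss}. Hoffman, Osserman and Schoen \cite{HOS} settled the case of constant mean curvature in 1982. The hemisphere cannot be enlarged, since the Gauss image of an unduloid can be an arbitrarily thin band around a great circle. The problem includes the Bernstein problem for entire graphs (see \cite{RS}), which for uniformly elliptic equations follows from a theorem of Simon \cite{Simon}.

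The closest earlier work is that of Fern\'andez, G\'alvez and Mira \cite[Theorems B, C, D]{FGM}. They gave an affirmative answer to Problem~\ref{problem} under each of the following hypotheses:
\begin{enumerate}
\item[(i)] the second fundamental form is bounded;
\item[(ii)] the equation is uniformly elliptic;
\item[(iii)] $g(0)=0$ and $I_f\ne\R$.
\end{enumerate}
Barbieri, G\'alvez, Lian and Zhang \cite[Section 7]{BGLZ} have since weakened the smoothness and symmetry required of $f$ in the first two results. These theorems leave the problem open when the equation is not uniformly elliptic and either $I_f=\R$ or $g(0)\neq0$. The passage from (i) to (ii) is a blow-up argument. It is not available in general, because the ellipticity may degenerate arbitrarily fast as $|A|\to\infty$.

Our starting point is a method that does not use the size of the ellipticity constants. Finn and Osserman \cite{FO} bounded the curvature of a minimal graph over a disk by showing that it cannot have second order contact with a Scherk surface over a square in that disk. Their sharp bound concerned a horizontal tangent plane. Kalaj \cite{Kalaj} constructed Scherk type comparison surfaces for every tangent plane. Kalaj and Melentijevi\'c \cite{KM} estimated their curvature, and so found the best constant $\pi^2/2$ in the inequality of Heinz \cite{Heinz}.

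\section{The main results}

Problem~\ref{problem} has an affirmative answer.

\begin{theorem}\label{main}
A complete elliptic Weingarten surface in $\R^3$ whose Gauss image lies in a closed hemisphere is a plane or a circular cylinder.
\end{theorem}

We deduce it from two statements. Most of the paper is devoted to the first.

\begin{theorem}\label{slope}
Every complete elliptic Weingarten multigraph satisfies $\inf\nu>0$.
\end{theorem}

The second carries the Scherk comparison over to equation \eqref{W}.

\begin{theorem}\label{heinz}
Let $g(0)=0$ and $\eps>0$. There is $R_0=R_0(g,\eps)$ such that every graph that satisfies \eqref{W} over a disk of radius $R\ge R_0$ has
\[
|K|\le\Big(\frac{\pi^2}{2}+\eps\Big)\frac1{R^2}
\]
at the point above the centre. The constant $\pi^2/2$ cannot be lowered for any such $g$.
\end{theorem}

\begin{remark}
Both proofs rest on the inequality $\det(A-A')\le0$ for two solutions at points with the same normal. In Theorem~\ref{heinz} the second solution is of Scherk type, and a degree count replaces the count of sides in \cite{FO,Kalaj}. In Theorem~\ref{slope} it is a vertical plane or cylinder.

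Several other ingredients have classical sources. Comparison at points with parallel normals goes back to Alexandrov; see \cite{GM}. Excluding concave boundary points of a surface spread over another one is the strategy of Efimov \cite{Efimov}. The square root barrier in Lemma~\ref{extend} imitates Finn's catenoid barrier \cite{Finn}, but we apply it to an intrinsic distance instead of the height. Lemma~\ref{stokes} is related to the integral estimates of \cite{Simon}. The last step for $g(0)\ne0$ expresses the instability of the cylinder; compare \cite{HOS,FGM}.
\end{remark}

\section{Proof of the main results}

We begin with the Scherk comparison. We then show that $\Pi$ is injective on intrinsic balls of a fixed radius. This gives a local bound for the total curvature, and finally a Harnack inequality for $\nu$.

\subsection{Scherk type Weingarten surfaces and auxiliary results}

\begin{lemma}\label{alg}
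If two symmetric operators $A,A'$ of a Euclidean plane satisfy \eqref{W}, then $\det(A-A')\le0$. Suppose moreover that $0\in I_f$, and put $c=f(0)$. There is $a=a(g)\in(0,1]$ such that, for every unit covector $\omega$, the eigenvalues $\mu_1\ge\mu_2$ of $P=A-c\,\omega\otimes\omega$ satisfy
\begin{equation}\label{S}
\min\{\mu_1,-\mu_2\}\ge a\min\{1,|P|\}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\delta_i=\kappa_i-\kappa_i'$. Since $f$ decreases, $\delta_1\delta_2\le0$. The eigenvalues of $A-A'$ have sum $\delta_1+\delta_2$. By the triangle inequality for trace-free parts, they differ by at least $|\delta_1-\delta_2|$. So they equal $\max\delta_i+e$ and $\min\delta_i-e$ with $e\ge0$. This proves the first claim.

The operator $A'=c\,\omega\otimes\omega$ satisfies \eqref{W}. For this choice, $\min|\delta_i|\ge a\min\{1,\max|\delta_i|\}$. Indeed, this holds for small $\delta_i$ because $f'<0$, and then for all $\delta_i$ by monotonicity. Adding $e$ to both $|\delta_i|$ preserves the inequality.
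\end{proof}

\begin{lemma}\label{contact}
Let a graph over $\D(0,R)$ and a model $Y$ both satisfy \eqref{W}. Suppose that above the origin the graph has normal $n_0$ and shape operator $A_Y(n_0)$. Then the radius of $Y$ at $n_0$ is at least $R$.
\end{lemma}

\begin{proof}
Suppose that the radius is less than some $R'<R$. Translate $Y$ so that $\Pi Y(n_0)=0$, and put
\[
\Phi(w)=w-\Pi Y(N(w)),\qquad w\in\D(0,R).
\]
On $\D(0,R')$ this map has degree one at all values near $0$. The differential of $X-Y\circ N$ is the endomorphism $\mathrm{Id}-A_Y^{-1}A$ of the tangent plane. By Lemma~\ref{alg},
\[
\det d\Phi=\frac{\det(A_Y-A)}{\det A_Y}\ge0 .
\]
Hence each regular value near $0$ has exactly one preimage in $\D(0,R')$.

Let $u$ define the graph, and let $w_0$ be a zero of $\Phi$. Near $N(w_0)$, write $Y$ as the graph of a function $v$. Then, as $w\to w_0$,
\[
\Phi=\mathrm{id}-(Dv)^{-1}\circ Du=-\big(D^2v(w_0)+o(1)\big)^{-1}D(u-v).
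\]
By (B), either $\Phi$ vanishes near $w_0$, or $w_0$ is an isolated zero of index $k-1$. So the interior of $\{\Phi=0\}$ is closed. It is therefore empty, since $\Phi\ne0$ for $|w|=R'$. At the origin $k\ge3$. Thus regular values near $0$ have at least two preimages, a contradiction.
\end{proof}

We quote the following from \cite[Theorem 3.1]{Kalaj} and \cite[Theorems 1.4 and 1.5]{KM}. For each $n_0$ in the open upper hemisphere there is a Scherk type minimal graph $z=v(x,y)$ over a quadrilateral that is inscribed in the unit circle and contains the origin. Above the origin it has normal $n_0$ and satisfies
\[
v_{xy}=0,\qquad 0<|K|\le\pi^2/2 .
\]
It has the form \eqref{EW} on $|q|<1$, where $F$ is the Poisson integral of a step function with four values. In particular $|\p(q)|\le C/(1-|q|)$.

\begin{lemma}\label{scherk}
Let $n_0\in\mathbb S^2_+$, and let $A_0$ be a symmetric operator on $n_0^\perp$ with eigenvalues $\pm1$. For each $b>\pi/\sqrt2$ there is a minimal model that has shape operator $A_0$ at $n_0$ and radius less than $b$ at $n_0$.
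\end{lemma}

\begin{proof}
Let $q_0$ correspond to $n_0$. Prescribing $A_0$ means prescribing a value $\p(q_0)=\p_0\ne0$. If $|q_0|=1$, take $\p=\p_0e^{j(q/q_0-1)}$ with $j$ large. The oscillation of $F$ on $|q|\le1$ is then $O(1/j)$.

Let $|q_0|<1$. Rotate about the vertical axis so that a graph with normal $n_0$ and shape operator $A_0$ has vanishing mixed derivative. This condition and the minimal surface equation determine the Hessian up to a real factor. So a dilation of the Scherk type surface by $\pm|K|^{1/2}$ has shape operator $A_0$ at $n_0$. For the dilated surface, $F(q_0)=0$ and $|F|\le\pi/\sqrt2$.

Now replace its datum $\p$ by $\p(rq)\p(q_0)/\p(rq_0)$ with $r<1$. This gives a model with the same shape operator at $n_0$. On $|q|\le r$ the two integrals in $F$ are $O(|\log(1-r)|)$. Hence the new projection is, up to a constant, $F(rq)+O((1-r)|\log(1-r)|)$ on $|q|\le1$. Take $r$ close to $1$.
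\end{proof}

\begin{lemma}\label{perturb}
Let $g(0)=0$, and let $Y_0$ be a minimal model. Let $n_j\to n_0$ in $\mathbb S^2_+$ and $\lambda_j\to\infty$. Let $A_j$ be symmetric operators on $n_j^\perp$ that satisfy \eqref{W} and $\lambda_jA_j\to A_{Y_0}(n_0)$. Then for large $j$ there are models $Y_j$ satisfying \eqref{W} such that $A_{Y_j}(n_j)=A_j$ and $Y_j/\lambda_j\to Y_0$ uniformly on $\mathbb S^2_+$.
\end{lemma}

\begin{proof}
Let $h_0$ be the support function of $Y_0$. We work on a closed cap $U$, slightly larger than $\mathbb S^2_+$, on which $2$ is not a Dirichlet eigenvalue of $-\Delta$. Then $\Delta+2$ has a bounded right inverse $\mathcal G:C^\alpha(U)\to C^{2,\alpha}(U)$. The surface with support function $\lambda h$ satisfies \eqref{W} if and only if $\Delta h+2h=G_\lambda(Q_h)$, where
\[
G_\lambda(Q)=-2\lambda\det Q\;g\Big(\frac{(\tr Q)^2-4\det Q}{4\lambda^2(\det Q)^2}\Big).
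\]
Since $g(0)=0$, we have $G_\lambda\to0$ in $C^2$ on compact subsets of $\{\det Q<0\}$ as $\lambda\to\infty$.

Constant data $\p$ in \eqref{EW} give a two-dimensional space of solutions of $\Delta e+2e=0$. At every point, $e\mapsto Q_e$ maps this space isomorphically onto the trace-free operators. Put $Q_j=-(\lambda_jA_j)^{-1}$, and consider the map
\[
h\longmapsto \hat h=h_0+\mathcal G\big(G_{\lambda_j}(Q_h)\big)+e .
\]
Here $e$ is chosen in that space so that $Q_{\hat h}(n_j)$ and $Q_j$ have the same trace-free part. For large $j$ this map is a contraction of a small ball about $h_0$ in $C^{2,\alpha}(U)$, and its fixed point $h_j$ tends to $h_0$.

Both $Q_{h_j}(n_j)$ and $Q_j$ satisfy $\tr Q=G_{\lambda_j}(Q)$. They are close to $Q_{h_0}(n_0)$, where $G_{\lambda_j}$ has a small Lipschitz constant. Hence their traces agree as well. Let $Y_j$ have support function $\lambda_jh_j$.
\end{proof}

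\begin{proof}[Proof of Theorem~\ref{heinz}]
Here $c=0$, so \eqref{S} holds for $P=A$. Suppose that there are graphs over disks of radii $R_j\to\infty$ whose curvatures $K_j$ at the centre satisfy
\begin{equation}\label{contra}
\liminf R_j^2|K_j|>\pi^2/2 .
\end{equation}

We may assume that $K_j\to0$. Indeed, suppose that $|K|>1/R_j$ over the concentric disk of radius $2\sqrt{R_j}/a$. There both principal curvatures exceed $a/\sqrt{R_j}$ in absolute value. So the meridian from the central normal to the equator lifts, through $N$, to a curve of length at most $\pi\sqrt{R_j}/(2a)$. This contradicts $\nu>0$. Hence, if $|K_j|>1/R_j$, we can move the centre by $O(\sqrt{R_j})$ to a point where $|K|=1/R_j$. After we shrink the disks accordingly, \eqref{contra} still holds.

Let $n_j$ and $A_j$ be the normal and the shape operator at the centre, and put $\lambda_j=|K_j|^{-1/2}$. By \eqref{S}, $\lambda_jA_j$ is bounded. Along a subsequence, $n_j\to n_0$ and $\lambda_jA_j\to A_0$. Since $g(0)=0$, the eigenvalues of $A_0$ are $\pm1$. Choose $b$ with $\pi/\sqrt2<b<\liminf R_j/\lambda_j$. Lemmas~\ref{scherk} and \ref{perturb} give models that satisfy \eqref{W}, have shape operator $A_j$ at $n_j$, and have radius less than $b\lambda_j<R_j$ there. This contradicts Lemma~\ref{contact}.

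For sharpness, take a minimal graph over a neighbourhood of the closed unit disk with $|K|$ close to $\pi^2/2$ at the centre \cite{FO}. For large $R$, the contraction principle gives a solution of $H=R\,g(R^{-2}(H^2-K))$ over the unit disk with the same boundary values. It tends to the minimal graph in $C^{2,\alpha}$ as $R\to\infty$. Its dilation by $R$ satisfies \eqref{W}.
\end{proof}

\subsection{The projection of a complete multigraph}\label{sec:proj}

In this subsection and the next, $\Sigma$ is a complete simply connected multigraph satisfying \eqref{W}, with $0\in I_f$ and $c=f(0)\ge0$. Since $\Pi$ is open, $\Sigma$ is not compact, so it is homeomorphic to a plane. \emph{Unless stated otherwise, constants depend only on $a$ and $c$.}

Put $D=-\det P\ge0$, with $P$ as in Lemma~\ref{alg}. By \eqref{S}, $D\ge a|P|\min\{1,|P|\}$. The proof of that lemma also gives $K\le-a|A|$ where $|A|\ge c+1$. Since $|K+D|\le c|P|$, we obtain
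\begin{equation}\label{basic}
\begin{gathered}
|P|\le C(\sqrt D+D),\qquad |K|\le D+c|P|,\qquad K\le C,\\
|A|+D\le C(1+|K|),\qquad |A|+|K|\le C(1+D).
\end{gathered}
\end{equation}

The curvature $K$ may be positive, so we introduce an auxiliary metric. For $w\in\R^2$ let $\tilde\I=e^{2\varphi}\I$, where $\varphi=k|\Pi-w|^2$. This metric is complete. Its curvature $\tilde K$ satisfies
\[
-e^{2\varphi}\tilde K=\Delta\varphi-K=2k(1+\nu^2)+4kH\langle\Pi-w,\Pi N\rangle-K .
\]
By \eqref{basic}, we can fix $k$ large and then $\rho$ small so that
\begin{equation}\label{aux}
\frac{1+|K|}{C}\le-\tilde K\le C(1+|K|),\quad e^\varphi\le2,\quad|\nabla\varphi|\le1\qquad\text{where }|\Pi-w|<\rho .
\end{equation}

Put $\kappa=c+1$. A \emph{section} is a continuous right inverse of $\Pi$. Two sections over a connected set coincide if they agree at one point.

\begin{lemma}\label{extend}
Every section $\sigma$ over $G=\{y<\kappa x^2\}\cap\D(0,\eps)$ extends to a neighbourhood of the origin.
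\end{lemma}

\begin{proof}
We may take $\eps<\rho$ as small as we wish. We identify $G$ with $\sigma(G)$ and use $\tilde\I$ with $w=0$. Put $t=\kappa x^2/2-y$. The arc $\Gamma=\{t\ge0\}\cap\partial\D(0,\eps/2)$ and the sets $G_j=\{t\ge1/j\}\cap\overline{\D(0,\eps/2)}$ are compact in $G$.

The domain $G$ is simply connected. In a uniformizing coordinate, choose a smooth radial subharmonic function $\Theta\ge0$ that grows so fast that $\hat\I=e^{2\delta\Theta}\tilde\I$ is complete on $G$ for every $\delta>0$. This metric has negative curvature. Hence the $\hat\I$-distance $d$ from a fixed point of $\Gamma$ is convex along $\hat\I$-geodesics. Given $j$, take $\delta$ so small that $\delta\Theta+\delta|\nabla\Theta|\le1$ on $G_j\cup\Gamma$. We claim that, for a large $\Lambda$ independent of $j$, the function
\[
d+\psi,\qquad \psi=\Lambda\sqrt{t-1/j},
\]
attains its maximum over $G_j$ on $\Gamma$.

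The maximum is not at a point of $\{t=1/j\}\setminus\Gamma$, since $d$ is Lipschitz and the inward derivative of $\psi$ there is $+\infty$. Suppose that it is at an interior point. As $d$ is convex and $1$-Lipschitz, the function $\psi$ has there gradient of length at most one and nonpositive Hessian, both with respect to $\hat\I$. With respect to $\I$ this gives $|\nabla\psi|\le C$ and $\nabla^2\psi\le C\,\I$. Therefore
\[
|\nabla t|^2\le\frac{C(t-1/j)}{\Lambda^2},\qquad
\nabla^2t\le\frac{dt\otimes dt}{2(t-1/j)}+\frac C\Lambda\,\I\le\frac{C'}{\Lambda}\,\I .
\]
On the other hand,
\[
\nabla^2t=\kappa\,dx\otimes dx+\langle V,N\rangle A,\qquad V=(\kappa x,-1,0).
\]
Let $o(1)$ denote quantities that are uniformly small with $\eps$ and $1/\Lambda$. Since $\nabla t$ is the tangential part of $V$, we have $|\langle V,N\rangle|=1+o(1)$ and $|\nabla x|=1+o(1)$. Take $\omega=dx/|\nabla x|$. For one choice of sign we obtain $\pm A\ge\kappa\,\omega\otimes\omega-o(1)\I$, and hence
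\[
\pm P\ge\omega\otimes\omega-o(1)\I .
\]
So one eigenvalue of $\pm P$ is at least $1-o(1)$, and the other is at least $-o(1)$. This contradicts \eqref{S} and proves the claim.

On $\Gamma$ the function $d+\psi$ is bounded independently of $j$. Since $\hat\I\ge\I$, the points $\sigma(0,y)$, $-\eps/2<y<0$, form a bounded subset of $\Sigma$. By completeness they accumulate, as $y\to0$, at a point of $\Sigma$. The local section through that point extends $\sigma$.
\end{proof}

\begin{proposition}\label{inj}
The projection $\Pi$ is injective on every intrinsic ball of radius less than $1/(8\kappa)$.
\end{proposition}

\begin{proof}
Let $\ell(p)$ be the largest radius such that there is a section over $\D(\Pi p,\ell(p))$ through $p$. If $\ell=\infty$ at some point, then $\Sigma$ is an entire graph and we are done. So let $\ell$ be finite. We use these disks as charts, and $\ell$ is continuous in them. The boundary of each disk contains a point $b$ across which its section does not extend. In that chart $\ell(w)\le|w-b|$, with equality at the centre.

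\emph{The function $\ell(w)-\kappa|w|^2$ is concave in every chart.} Otherwise there are a point $w_0$, a unit vector $e=(e_1,e_2)$ and $\beta\in\R$ such that
\[
\ell(w_0+te)\ge\ell(w_0)+\beta t+\kappa t^2\qquad\text{for small }|t|.
\]
Choose coordinates so that $w_0=(0,-\ell(w_0))$ and the corresponding point $b$ is the origin. The inequality $\ell(w)\le|w|$ forces $\beta=-e_2$ and $e_1\neq0$. The top point of the disk about $w_0+te$ then has abscissa $te_1$ and ordinate at least $\kappa t^2$. So these disks cover $\{y<\kappa x^2\}$ near the origin. Their sections agree at $w_0$, and hence on all overlaps. By Lemma~\ref{extend} the section extends across $b$, a contradiction.

Combining concavity with the bound $\ell\le|\cdot-b|$, we find for each point $w$ of a chart a unit vector $e$ such that
\begin{equation}\label{super}
\ell(w')\le\ell(w)+\langle e,w'-w\rangle+\kappa|w'-w|^2\qquad\text{throughout the chart.}
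\end{equation}

Suppose now that $p\ne p'$ lie in a ball as in the statement and that $\Pi p=\Pi p'$. Join them by a path of length less than $1/(4\kappa)$, and let $\eps$ be the minimum of $\ell$ on it. Among all paths from $p$ to $p'$ in $\{\ell\ge\eps\}$, choose $\gamma$ with the shortest projection. It exists by the Arzel\`a--Ascoli theorem, because the charts along such paths have radius at least $\eps$. It is simple.

Let $w_1$ be a point of the loop $\Pi\gamma$ at maximal distance $s$ from $\Pi p$. Then $0<s<1/(8\kappa)$. We work in the chart centred at the corresponding point of $\gamma$. Take a closed disk $E$ of radius $2s$ that omits $w_1$ and contains all of $\overline{\D(\Pi p,s)}$ except a very small neighbourhood of $w_1$. Let $\gamma_0$ be the maximal subarc of $\gamma$ through $w_1$ that lies outside $E$. Let $\gamma_1$ be the short arc of $\partial E$ with the same endpoints.

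The arc $\gamma_1$ is shorter than $\gamma_0$, so it has an interior point $w$ with $\ell(w)<\eps$. The right side of \eqref{super} is less than $\eps$ on an open disk $O\ni w$ of radius greater than $1/(2\kappa)$. Thus $O$ misses $\gamma_0$, and the connected set $O\setminus E$ misses the small Jordan curve $\gamma_0\cup\gamma_1$. But $O\setminus E$ has points inside this curve, next to $w$, and also points outside it. This is a contradiction.
\end{proof}

\subsection{Total curvature and a Harnack inequality}

Where $\nu<1$, write $N=(\beta\cos\theta,\beta\sin\theta,\nu)$ with $\beta=\sqrt{1-\nu^2}$. Let $\omega_1,\omega_2$ be the coframe dual to
\[
e_1=(\sin\theta,-\cos\theta,0),\qquad e_2=(-\nu\cos\theta,-\nu\sin\theta,\beta).
\]
From now on $P$ and $D$ are formed with $\omega=\omega_1$, and with any $\omega$ where $\nu=1$. Integrals over subsets of $\Sigma$ are taken with respect to area.

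\begin{lemma}\label{stokes}
Let $\phi\ge0$ be Lipschitz with compact support. Let $\chi=\chi(\nu)\ge0$ be a nonincreasing $C^1$ function, and suppose that $\nu\le1/2$ wherever $\phi\chi\ne0$. Then
\begin{equation}\label{C1}
\int\phi\,\big(|\chi'|D+c^2\nu\chi\big)\le C\int\chi\,\big(|\nabla\phi|+\nu\phi\big)\big(\sqrt D+D\big).
\end{equation}
Further, let $0<\tau\le1/4$ and $\eps\in\{1/8,1\}$. Let $0\le\psi\le1$ have compact support $E$ and satisfy $|\nabla\psi|\le L$, where $L\ge1$. Then
\begin{equation}\label{C2}
\int_{\{\nu<\tau\}}\psi^8D\le C\tau^{1+\eps}\int_E\nu^{1-\eps}\big(|\nabla\psi|^2+\tau^2\big)+C(L\tau)^8\int_ED .
\end{equation}
\end{lemma}

\begin{proof}
We have $\beta\,d\theta=A(e_1,\cdot)$, $d\nu=-\beta P(e_2,\cdot)$ and $d\omega_1=-\nu\,d\theta\wedge\omega_2$. So the form $\eta=d\theta-c\,\omega_1/\beta=P(e_1,\cdot)/\beta$ satisfies
\[
d\nu\wedge\eta=-D\,\omega_1\wedge\omega_2,\qquad
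d\eta=\frac{c\nu}{\beta^2}\,(c+P_{11}-P_{22})\,\omega_1\wedge\omega_2 .
\]
Now \eqref{C1} follows from $\int d(\phi\chi\eta)=0$ and \eqref{basic}.

Take $\phi=\psi^8$ and $\chi=(1-(\nu/2\tau)^\eps)_+^2$. Then $\chi\le C\tau^\eps\nu^{1-\eps}|\chi'|\le C'\tau|\chi'|$. By Young's inequality, the term with $\sqrt D$ in the right integrand of \eqref{C1} is at most
\[
\tfrac14\psi^8|\chi'|D+C\tau^\eps\nu^{1-\eps}\big(|\nabla\psi|^2+\tau^2\big).
\]
The term with $D$ is at most $CL\psi^7\chi D$. This is at most $\frac14\psi^8|\chi'|D$ where $\psi\ge C''L\tau$, and at most $CL(L\tau)^7D$ elsewhere. Absorb the two quarters on the left, and use that $|\chi'|\ge1/(C\tau)$ for $\nu<\tau$.
\end{proof}

Fix $o\in\Sigma$, and use the metric $\tilde\I$ with $w=\Pi o$. In the rest of this subsection, distances, geodesics, the balls $B_r(p)$ and their areas $|B_r(p)|$ refer to $\tilde\I$. We put $B_r=B_r(o)$. All balls used lie in $B_{r_0}$. The constants $r_0\ll\min\{\rho,1/\kappa\}$ and $\tau_0\le1/4$ will be decreased finitely many times. By Proposition~\ref{inj}, $\Pi$ is injective on $B_{r_0}$. Hence
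\begin{equation}\label{planar}
\int_{B_{r_0}}\nu\le\pi r_0^2 .
\end{equation}

The injectivity radius at points of $B_{r_0}$ exceeds $2r_0$. Indeed, by \eqref{aux} there are no conjugate points within that distance. A simple geodesic loop of length at most $4r_0$ would bound a disk. Since $\Pi$ is open, that disk would project into the convex hull of the projected loop, and so into $\D(w,\rho)$. The Gauss--Bonnet formula excludes this.

Let $T(E)$ be the total absolute curvature of $E$ in the metric $\tilde\I$. The length of $\partial B_r(p)$ has derivative $2\pi+T(B_r(p))$. Therefore
\begin{equation}\label{polar}
\begin{gathered}
\pi r^2\le|B_r(p)|\le r^2\big(\pi+\tfrac12T(B_r(p))\big),\\
T(B_{r/2}(p))\le\frac2r\operatorname{length}\partial B_r(p).
\end{gathered}
\end{equation}
In the next three lemmas, $0<\tau\le\tau_0$ and $0<s\le r_0$.

\begin{lemma}\label{band}
Suppose that $\nu(p)\ge\tau$, and that $\nu\le\tau/4$ at some point of $B_s(p)$. Then
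\[
\int_{B_{2s}(p)\cap\{\tau/4<\nu<\tau/2\}}\big(\sqrt D+D\big)\ge\frac{\tau s}{C}.
\]
\end{lemma}

\begin{proof}
Let $t\in(\tau/4,\tau/2)$ be a regular value of the $C^2$ function $\nu$. The component of $\{\nu>t\}$ that contains $p$ has a boundary curve $\gamma$ that meets $B_s(p)$. If $\gamma$ leaves $B_{2s}(p)$, then its length in that ball is at least $s$.

Otherwise $\gamma$ bounds a disk. By (A), $\nu\ge t$ in this disk, so the disk contains $p$. We have $|Du|=\sqrt{1-t^2}/t>1.9/\tau$ on $\gamma$, while $|Du(p)|\le1/\tau$. Since $1.9\cos\frac12>1$, property (A) forces $\int_\gamma|d\theta|\ge1$.

Integrate over $t$ by the coarea formula. The area density of $|d\nu\wedge d\theta|$ is $|K|$. So the integral of $|\nabla\nu|+|K|$ over the set in the statement is at least $\tau s/C$. It remains to use $|\nabla\nu|\le|P|$ and \eqref{basic}.
\end{proof}

Define
\[
\mu(E)=\int_E\nu+\int_{E\cap\{\nu<\tau\}}D .
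\]
Call a point $p$ \emph{good} if $\mu(B_{4s}(p))\le c_1\tau^2s^2$, and \emph{bad} otherwise. The constant $c_1\in(0,1]$ is fixed by the next lemma.

\begin{lemma}\label{good}
If $c_1$ is small and $p$ is good, then $\nu<\tau$ on $B_{2s}(p)$, and $N(B_s(p))$ has diameter at most $Cs$.
\end{lemma}

\begin{proof}
Suppose that $\nu(p')\ge\tau$ for some $p'\in B_{2s}(p)$. If $\nu>\tau/4$ on $B_s(p')$, then $\mu(B_{4s}(p))\ge\tau s^2/C$. If not, Lemma~\ref{band} gives $\mu(B_{4s}(p))\ge\tau^2s/C$, because $\sqrt D\le4\nu/\tau+D$ where $\nu>\tau/4$. Both cases are impossible for small $c_1$.

By \eqref{basic} and \eqref{aux} we now have $T(B_{2s}(p))\le C|B_{2s}(p)|+Cs^2$. Since $r_0$ is small, \eqref{polar} gives $|B_{2s}(p)|\le Cs^2$. Hence $\int_{B_{2s}(p)}|A|\le Cs^2$. So for some $r\in(s,2s)$ the curve $N(\partial B_r(p))$ has length at most $Cs$. Apply (A).
\end{proof}

The following lemma says that a steep embedded sheet cannot wind many times around a point.

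\begin{lemma}\label{spiral}
Let $t=16s$. Suppose that the bad points of $\overline{B_{300t}(p)}$ are covered by $m$ balls of radius $t/2$. Then $T(B_{t/2}(p))\le162(m+1)$.
\end{lemma}

\begin{proof}
By \eqref{polar}, it suffices to show that $\partial B_t(p)$ has length at most $81(m+1)t$. Suppose that it is longer. Let $d$ be the distance from $p$. Since $\tilde K<0$, radial projection from $\{d\ge t\}$ onto $\partial B_t(p)$ multiplies lengths by at most $t/d$. A covering ball that meets $\{2t\le d\le300t\}$ therefore projects into an arc of length $t$. So there is an arc $J\subset\partial B_t(p)$ of length $80t$ such that the polar rectangle $S$ over $J$, given by $2t\le d\le300t$, consists of good points.

Let $p_0$ be the point with $d=100t$ on the middle ray of $S$. Translate so that $X(p)=0$. Rotate about the vertical axis so that $N(p_0)$ is within $2\tau_0$ of $(0,-1,0)$. Put $\zeta=(x,z):\Sigma\to\R^2$.

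Call a point of $S$ \emph{accessible} if some point of its radial segment in $S$ can be joined to $p_0$ by a curve in $S$ of length at most $3000t$. By Lemma~\ref{good}, $N$ is within $Cr_0+2\tau_0$ of $(0,-1,0)$ on the ball of radius $s$ about any accessible point. Hence $\zeta$ is bi-Lipschitz on the concentric ball of radius $s/3$, with a constant that tends to $1$ as $r_0,\tau_0\to0$.

The rays from $p$ are minimizing. So, if an accessible radial segment is cut into pieces of length $s/4$, the chords of the $\zeta$-images of consecutive pieces are nearly parallel. The number of pieces is bounded by an absolute constant. Also $|\zeta|\le d$ everywhere. For small $r_0$ and $\tau_0$ we conclude that
\begin{equation}\label{zeta}
d-5t\le|\zeta|\le d\qquad\text{at all accessible points.}
\end{equation}

Thus $\zeta(p_0)$ lies on the boundary of a square $[-b,b]^2$ with $67t\le b\le100t$. Run three times counterclockwise around this square, and lift the path through $\zeta$, starting at $p_0$. As long as the lift stays in $S$, its length is at most $2500t$, and it satisfies $67t\le d\le147t$ by \eqref{zeta}. Its radial projection then has length at most $2500t/67<40t$. So the lift never reaches $\partial S$, and it exists for all three turns.

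Consider five consecutive full sides of the lift: bottom, right, top, left, bottom. The three horizontal ones project under $\Pi$ to graphs of functions $y_0,y_1,y_2$ on $[-b,b]$, in this order. Along the two vertical ones, $y$ increases strictly with $z$, because $\nu>0$ and the second component of $N$ is negative. They project onto the segments
\[
\{b\}\times[y_0(b),y_1(b)]\qquad\text{and}\qquad\{-b\}\times[y_2(-b),y_1(-b)].
\]
Since $\Pi$ is injective, points at different heights have different projections. Hence $y_0<y_1$ and $y_2<y_1$ everywhere. If $y_0<y_2$ everywhere, then $(b,y_2(b))$ is interior to the first segment. This is impossible, since the height over that interior exceeds $-b$. The second segment excludes in the same way that $y_2<y_0$ everywhere.

So $y_0=y_2$ at some point, and by injectivity the lift closes up after one turn. We obtain a loop on which $\zeta$ winds once around $0$. This loop is contractible in the polar rectangle $67t\le d\le147t$ over its radial projection. There $\zeta\ne0$ by \eqref{zeta}, a contradiction.
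\end{proof}

\begin{proposition}\label{total}
We have $T(B_{r_0/2})\le C$.
\end{proposition}

\begin{proof}
Put $M(r)=\max\{T(B_r),\tau_0^{-8}\}$. Let $r_0/2\le r<r+\delta\le r_0$, and take
\[
M=M(r+\delta),\qquad\tau=M^{-1/8},\qquad s=10^{-5}\delta .
\]
By \eqref{basic} and \eqref{aux}, $\int_{B_{r+\delta}}(1+D)\le CM$. H\"older's inequality and \eqref{planar} give $\int_{B_{r+\delta}}\nu^{7/8}\le CM^{1/8}$. Apply \eqref{C2} with $\eps=1/8$, $L=C/\delta$ and $\psi=1$ on $B_{r+\delta/2}$. This yields
\[
\mu(B_{r+\delta/2})\le C\delta^{-8}.
\]

Choose a maximal $8s$-separated set of bad points in $B_{r+\delta/4}$, and let $m$ be its cardinality. The balls of radius $4s$ about these points are disjoint, so
\[
m\le C\delta^{-8}\tau^{-2}s^{-2}\le C\delta^{-10}M^{1/4}.
\]
The balls of radius $8s$ about them cover the bad points of $B_{r+\delta/4}$. Lemma~\ref{spiral} applies to each of these balls that meets $B_r$. At good points $\nu<\tau$. Hence
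\[
T(B_r)\le162\,m(m+1)+C|B_r|+C\mu(B_r).
\]
For small $r_0$, \eqref{polar} gives $C|B_r|\le1+\frac12T(B_r)$. We now fix $r_0$ and $\tau_0$, and obtain
\[
M(r)\le C\delta^{-20}M(r+\delta)^{1/2}.
\]
Iterate this along the radii $(1-2^{-j})r_0$, $j\ge1$. Since $M(r_0)$ is finite, we get $M(r_0/2)\le C$.
\end{proof}

\begin{proposition}\label{harnack}
There are $s_1,\tau_1>0$, depending only on $a$ and $c$, such that $\nu(o)\le\tau_1$ implies $\nu<4\nu(o)$ at all points within $\I$-distance $s_1$ of $o$.
\end{proposition}

\begin{proof}
Let $s$ be small, and suppose that $\tau=4\nu(o)\le s^5$. By Proposition~\ref{total} and \eqref{polar}, $|B_r|\le Cr^2$ for $r\le r_0/2$. So the logarithmic cutoff $\psi$ between the radii $3s$ and $r_0/2$ satisfies $\int|\nabla\psi|^2\le C/|\log s|$ and $|\nabla\psi|\le C/s$. From \eqref{C2} with $\eps=1$,
\[
Z:=\int_{B_{3s}\cap\{\nu<\tau\}}D\le\frac{C\tau^2}{|\log s|}.
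\]
Suppose that $\nu(p)\ge\tau$ for some $p\in B_s$. Lemma~\ref{band} and the Cauchy--Schwarz inequality give
\[
\tau s\le C\big(s\sqrt Z+Z\big)\le C'\tau s\,|\log s|^{-1/2}.
\]
This is false for a small fixed $s$. Take $s_1=s/3$ and $\tau_1=s^5/4$.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{slope}]
We may pass to the universal cover. Reflecting in a horizontal plane, with the normal kept upward, replaces $g$ by $-g$. So we may assume that $g(0)\ge0$. There are three cases.

\smallskip
\emph{Case 1: $g(0)=0$.} Then $c=0$. For $0<\lambda\le1$, the surface $\lambda X$ satisfies an elliptic Weingarten equation, and it satisfies \eqref{S} with the same $a$. Apply Proposition~\ref{harnack} to it and let $\lambda\to0$. We find that $\nu(o)\le\tau_1$ implies $\nu<4\nu(o)$ on all of $\Sigma$. Since $\nu>0$, it follows that $\inf\nu>0$.

\smallskip
\emph{Case 2: $g(0)>0$ and $0\in I_f$.} Then $c>0$. Suppose that $\nu(o_j)\to0$, and let $\cB_R$ be the $\I$-ball of radius $R\ge1$ about $o_j$. By Proposition~\ref{total} and \eqref{polar}, there is $r_1>0$ with the following properties. On every $\I$-ball of radius $r_1$ we have $\int(1+D)\le C$, and every $\I$-ball of radius $r_1/10$ has area at least $1/C$. Hence $\cB_{2R}$ is covered by at most $C(R)$ balls of radius $r_1$. Placing disjoint small balls along a ray gives a lower bound for the area. Thus
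\begin{equation}\label{large}
\int_{\cB_{2R}}(1+D)\le C(R),\qquad \operatorname{area}\cB_{R/2}\ge R/C .
\end{equation}

Fix $R$. Repeated use of Proposition~\ref{harnack} shows that $\sup_{\cB_{2R}}\nu\to0$ as $j\to\infty$. So for large $j$ we may apply \eqref{C1} with $\chi=1/\nu$ and $\phi=\psi^2$, where $\psi$ vanishes outside $\cB_{2R}$. Young's inequality gives
\begin{equation}\label{unstable}
\int\psi^2\Big(\frac{D}{\nu^2}+c^2\Big)\le C\int\big(|\nabla\psi|^2+\nu^2\psi^2\big)(1+D).
\end{equation}
First take $\psi=1$ on $\cB_R$. Then \eqref{large} shows that $\int_{\cB_R}D\to0$. Hence $\int_{\cB_R}|K|\to0$ by \eqref{basic}. On every complete surface we have the Fiala--Hartman inequality \cite{Hartman}
\[
\operatorname{area}\cB_R\le R^2\Big(\pi+\frac12\int_{\cB_R}|K|\Big).
\]
Now use \eqref{unstable} again, with $\psi=1$ on $\cB_{R/2}$, $\psi=0$ outside $\cB_R$, and $|\nabla\psi|\le2/R$. For large $j$ we get $c^2\operatorname{area}\cB_{R/2}\le C$, with $C$ independent of $R$. For large $R$ this contradicts \eqref{large}.

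\smallskip
\emph{Case 3: $0\notin I_f$.} We show that this case does not occur. Constants here may depend on $\Sigma$. The interval $I_f$ lies in $(0,\infty)$, and it is unbounded, because $\kappa_1-\kappa_2$ is unbounded along the curve \eqref{W}. So $K>0$. By Stoker's theorem \cite{Stoker}, $\Sigma$ bounds an unbounded convex body, and $\int K\le4\pi$.

Let $\Sigma_R$, $R\ge2$, be the part of $\Sigma$ within distance $R$ of a fixed tangent plane. By convexity it is compact, of diameter at most $CR$. The perimeter of the sections parallel to that plane is a positive concave function on $(0,\infty)$, so it does not decrease. Hence $\operatorname{area}\Sigma_R\ge R/C$. The outer normal segments of length $R$ over $\Sigma_R$ are disjoint. They fill a volume of at least $R^2\int_{\Sigma_R}H$ inside a ball of radius $CR$. Therefore $\int_{\Sigma_R}H\le CR$.

Let $t>g(0)$. At each point, either $2H\ge t$, or $\kappa_1\le t$ and then $K\ge g(0)f(t)>0$. So $t\le2H+C_tK$. Integrate over $\Sigma_R$, divide by $R$, and let $R\to\infty$. We obtain $t\le C$, with $C$ independent of $t$. This is a contradiction.
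\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Rotate so that $\nu\ge0$. By \cite[Lemma A]{FGM}, an elliptic Weingarten surface with $\nu\ge0$ is either a multigraph or a piece of a plane or a circular cylinder. In the second case completeness finishes the proof.

In the first case, $\inf\nu>0$ by Theorem~\ref{slope}. Since $|d\Pi(v)|\ge\nu|v|$ and $\Sigma$ is complete, $\Pi$ is a covering of the plane. So $\Sigma$ is an entire graph. If $g(0)\neq0$, we may assume that $g(0)>0$. Lower a sphere of radius $1/g(0)$ from above until it touches the graph. With its inner normal this sphere satisfies \eqref{W}, and the contact contradicts the strong maximum principle. Hence $g(0)=0$. Theorem~\ref{heinz}, with $R\to\infty$, gives $K\equiv0$. By \eqref{S} we get $A\equiv0$, so $\Sigma$ is a plane.
\end{proof}

\end{document}
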